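\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{On weak uniqueness for some jump processes\\ with arbitrary L\'evy measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove well-posedness of the martingale problem for L\'evy-type operators with jump kernel $\kappa(z,y)\nu(dy)$, where $\kappa$ is bounded above and below and H\"older continuous in $z$, with any exponent. For symmetric kernels the L\'evy measure $\nu$ is arbitrary; otherwise we impose a sector condition. A linear drift and a degenerate diffusion part are allowed. The analogous assumptions on the symbol do not imply uniqueness, even with $s<d/8$ derivatives. The method also applies to superprocesses whose branching mechanism, possibly of infinite variance, depends on the population. We combine localization with a global estimate for the perturbation series, which is proved in general form in the Appendix.
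\end{abstract}

\section{Introduction}

We study uniqueness in law for processes on $\R^d$ with generator
\begin{equation}\label{L}
\begin{split}
\cL f(z)={}&\lan Az+b(z),Df(z)\ran+\tfrac12{\rm Tr}(Q(z)D_x^2f(z))\\
&+\int\big(f(z+y)-f(z)-1_{\{|y|\le1\}}\lan y,Df(z)\ran\big)\,\kappa(z,y)\,\nu(dy),
\qquad f\in C_c^\infty(\R^d).
\end{split}
\end{equation}
Here $A$ is a real matrix, $x$ collects the first $d_0$ coordinates of $z$ ($0\le d_0\le d$), $Q(z)$ is a symmetric $d_0\times d_0$ matrix and $\nu$ is a L\'evy measure. The basic case is $A=0$, $b=0$, $d_0=0$, with a symmetric kernel. For diffusions, ellipticity and continuity imply uniqueness \cite{SV}. We ask whether, for jumps, two-sided bounds and H\"older continuity of $\kappa$ imply uniqueness \emph{whatever the measure $\nu$ is}. Theorem \ref{main1} shows that they do.

To our knowledge, all earlier results restrict either the noise or the smoothness of the coefficients (see the surveys \cite{Ba,BSW}). If $d_0=d$, the jumps are a lower order term \cite{St}. For pure jump operators with H\"older coefficients one assumes that $\nu$ is of stable type or has weak scaling properties, and uses Schauder or heat kernel estimates \cite{BT,MP,GS,KKS}. Degenerate equations with a drift as in \eqref{L} have been treated for noises of stable type under a hypoellipticity condition \cite{MM}. General measures of finite variation can be handled if $\kappa$ is Lipschitz \cite{Gr}.

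The closest results for general noises are those of Jacob \cite{Ja}, Hoh \cite{Ho}, and Kallsen and Kr\"uhner \cite{KK}. They compare the \emph{symbol} of $\cL$ with a fixed L\'evy exponent, and need a number of derivatives in $z$ which grows with $d$. Theorem \ref{main3} shows that, for arbitrary exponents, such growth cannot be avoided if one only assumes bounds on the symbol. Thus the H\"older theory holds for kernels and fails for symbols.

Our method also covers an infinite dimensional version of the question. Let $E$ be a compact metric space, $\cM$ the space of finite measures on $E$ with the weak topology, and $G$ the generator of a conservative Feller semigroup on $C(E)$. Set $e_\phi(\mu)=e^{-\mu(\phi)}$ and consider, on the linear span of the $e_\phi$ with $0<\phi\in D(G)$,
\begin{equation}\label{S}
\cL e_\phi(\mu)=\mu\big(\Psi_{a(\mu)}(\phi)-G\phi\big)\,e_\phi(\mu).
\end{equation}
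For $a=(b,\kappa)$ we write $\Psi_a(\phi)(x)=\Psi_a(x,\phi(x))$, where
\[
\Psi_a(x,\lambda)=b(x)\lambda+\int_{[0,\infty)}H(\lambda,u)\,\kappa(x,u)\,\Lambda(du),
\qquad H(\lambda,u)=\frac{e^{-\lambda u}-1+\lambda u}{u^2},
\]
and $H(\lambda,0)=\lambda^2/2$. This is a superprocess with an interactive branching mechanism. The uniqueness problem for such models goes back to M\'el\'eard and Roelly \cite{MR} and to Perkins (see \cite{Pe} and \cite[Section 3]{WYZ}). For quadratic branching there are results on finite and countable spaces \cite{ABBP,BP1,BP2} and on the line \cite{JXY,LXY}; see also \cite{DM} for Fleming--Viot processes. Theorem \ref{main2} allows infinite variance, any Feller motion and any H\"older exponent.

We follow the scheme used by Priola \cite{Pr} for degenerate diffusions. One freezes the coefficients but keeps the unbounded linear part, proves a global estimate for the frozen process, deduces uniqueness for small perturbations, and localizes. In \cite{Pr} the global estimate is an $L^p$-estimate, combined with a bound on the density. Our frozen process may have no density. We estimate instead the $n$-th term of the perturbation series in the supremum norm. This term is a Taylor coefficient of a function of $n$ complex variables. Fourier analysis gives a crude bound for that function, while at real points it is bounded by $1$ for probabilistic reasons. The two-constants theorem then reduces the crude bound to an arbitrarily small power. Playing real contractivity against a complex spectral bound is in the spirit of Stein \cite{Ste}. A different iterated expansion has recently been used to reach all H\"older exponents for the stochastic heat equation \cite{Ha}.

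We do not treat merely continuous coefficients, operators of variable order, or interaction in the motion $G$.

Section 2 states the results. Section 3 deals with small perturbations of constant coefficients, and Section 4 contains the localization and the counterexample. The perturbation principle is proved in the Appendix.

\paragraph{Basic assumptions.}
We refer to \eqref{L} as case (L) and to \eqref{S} as case (S). In case (L), to a constant triple $a=(b,Q,\kappa)$, with $\kappa=\kappa(y)$ bounded and Borel, we associate
\[
q_a(\xi)=-i\lan b,\xi\ran+\tfrac12\lan Q\xi',\xi'\ran
+\int\big(1-e^{i\lan\xi,y\ran}+i\lan\xi,y\ran1_{\{|y|\le1\}}\big)\kappa(y)\nu(dy),
\]
where $\xi'=(\xi_1,\dots,\xi_{d_0})$. We put $a(z)=(b(z),Q(z),\kappa(z,\cdot))$, $q(z,\xi)=q_{a(z)}(\xi)$ and
\[
\psi(\xi)=\tfrac12|\xi'|^2+\int(1-\cos\lan\xi,y\ran)\,\nu(dy).
\]

\begin{hypothesis}\label{hy1}
The function $\kappa$ is bounded and Borel, and $|b(z)|^2+\|Q(z)\|\le C(1+|z|^2)$. For each ball there are $\eta,\alpha\in(0,1]$ and $C>0$ such that, for $z,z'$ in the ball and all $y,\xi$:

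(i) $Q(z)\ge\eta I$ and $\kappa(z,y)\ge\eta$;

(ii) $|b(z)-b(z')|+\|Q(z)-Q(z')\|+|\kappa(z,y)-\kappa(z',y)|\le C|z-z'|^\alpha$;

(iii) $|\im q(z,\xi)-\im q(z',\xi)|\le C|z-z'|^\alpha(1+\psi(\xi))$.
\end{hypothesis}

Condition (iii) is empty if $b=0$ and the measures $\kappa(z,y)\nu(dy)$ are symmetric. It follows from (ii) if
$|\xi|+\int_{|y|\le1}|\lan\xi,y\ran|\wedge|\lan\xi,y\ran|^3\,\nu(dy)\le C(1+\psi(\xi))$.
It cannot be omitted, as the equation $\dot z=|z|^{1/2}$ shows. In case (L) we denote by $Y$ the Banach space of real triples with finite norm
\[
\|a\|=|b|+\|Q\|+\|\kappa\|_\infty+\sup_\xi\frac{|\im q_a(\xi)|}{1+\psi(\xi)}.
\]

In case (S), $Y$ is the space of real pairs $a=(b,\kappa)$, with $b\in C(E)$ and $\kappa(x,u)$ bounded, Borel and continuous in $x$. Its norm is $\|b\|_\infty+\|\kappa\|_\infty$. For $g:\R^m\to Y$, $\|g\|_\alpha$ is the sum of the supremum norm and the $\alpha$-H\"older seminorm.

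\begin{hypothesis}\label{hy2}
(i) $\Lambda\ne0$ is a Radon measure on $[0,\infty)$, and $\int_{(v,\infty)}\frac vu\,\Lambda(du)\le C\Lambda([0,v])$ for all $v>0$.

(ii) The map $a:\cM\to Y$ is bounded, and $\inf_{x,u}\kappa(\mu,x,u)>0$ for each $\mu$.

(iii) For each $R$ there are $m\ge1$, $\alpha\in(0,1]$, $h_l\in C(E;\R^m)$ with $|h_l|\le1$, and $g_l:\R^m\to Y$ with $\sum_{l\ge1}\|g_l\|_\alpha<\infty$, such that $a(\mu)=\sum_lg_l(\mu(h_l))$ whenever $\mu(1)\le R$.
\end{hypothesis}

\paragraph{Two examples.}
Consider a particle whose velocity jumps by $\pm2^{-n!}$, each at rate $2^{3n!/2}\kappa_n(z)$, where $z\in\R^2$ is the velocity--position pair. If the $\kappa_n$ take values in $[1,2]$ and are uniformly H\"older continuous, Hypothesis \ref{hy1} holds. The velocity has infinite variation, and $\psi$ tends to $0$ along the velocity frequencies $2\pi2^{n!}$. So no lower scaling condition holds.

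Next let $E$ be a torus of any dimension, $\rho$ a smooth kernel and $\beta\in(0,1]$. The mechanism $c(x,\rho*\mu(x))\,\lambda^{1+\beta}$ satisfies Hypothesis \ref{hy2} if $c$ is positive, bounded, continuous, and uniformly H\"older in its second variable (see Remark \ref{kernel}). Up to a constant, $\Lambda(du)=u^{-\beta}du$ if $\beta<1$ and $\Lambda=\delta_0$ if $\beta=1$.

\paragraph{Notations.}
$B_b(S)$, $C_b(S)$ and $C_0(S)$ are the spaces of bounded Borel functions, of bounded continuous functions, and of continuous functions vanishing at infinity. Functions may be complex valued. A \emph{contraction} is a linear operator on $B_b(S)$ of norm at most $1$. On $\R^d$ we write $e_\xi(z)=e^{i\lan\xi,z\ran}$. Constants $c,C>0$ may change from line to line.

\section{Basic definitions and main results}

Let $S$ be $\R^d$ or $\cM$. Both are locally compact Polish spaces.

\begin{definition}
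A c\`adl\`ag $S$-valued process $Z$ \emph{solves the martingale problem} for $\cL$ if $f(Z_t)-\int_0^t\cL f(Z_s)ds$ is a martingale for each $f$ in the domain of $\cL$. The problem is \emph{well-posed} if for each initial law there is a solution, and its law is unique.
\end{definition}

We use three facts from Chapter 4 of \cite{EK}: Theorems 5.4 and 3.8 for (a), Corollary 4.3 for (b), and Theorems 6.1 and 6.2 for (c). The version of (c) for continuous paths is in the Appendix of \cite{Pr}.

\begin{theorem}\label{EK}
Let $\cL$ be a densely defined linear operator on $C_0(S;\R)$.

(a) Suppose that $\cL$ satisfies the positive maximum principle, and that $f_n\to1$, $\cL f_n\to0$ boundedly and pointwise for some sequence $(f_n)$. Then solutions exist for every initial law.

(b) If any two solutions with the same initial law have the same one dimensional marginals, then any two such solutions have the same law.

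(c) Suppose that solutions exist for every initial law. Suppose also that each point has an open neighbourhood $U$ such that $\cL f=\cL_Uf$ on $U$ for all $f$, where $\cL_U$ has the same domain and a well-posed martingale problem. Then the martingale problem for $\cL$ is well-posed.
\end{theorem}

\begin{remark}\label{exist}
Part (a) applies under Hypothesis \ref{hy1}, with $f_n=\chi(\cdot/n)$ for a cut-off function $\chi$.

In case (S), for constant $a$ with $\kappa\ge0$, the classical superprocess solves the martingale problem \cite[Chapters 2 and 7]{Li}. Its transition semigroup maps $e_\phi$, $\phi>0$, to $e_{\phi_t}$, where $\dot\phi_t=G\phi_t-\Psi_a(\phi_t)$ and $\phi_0=\phi$. Now let $a(\cdot)$ be bounded and continuous, with $\kappa\ge0$. At each point $\cL$ agrees with the generator of a classical superprocess, so it is well defined and satisfies the positive maximum principle. Its domain is dense in $C_0(\cM)$ by the Stone--Weierstrass theorem. Since $|\cL e_{1/n}(\mu)|\le Cn^{-1}\mu(1)e^{-\mu(1)/n}$, part (a) applies again.
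\end{remark}

Our main result is the first of the following theorems.

\begin{theorem}\label{main1}
Under Hypothesis \ref{hy1} the martingale problem for \eqref{L} is well-posed.
\end{theorem}

\begin{theorem}\label{main2}
Under Hypothesis \ref{hy2} the martingale problem for \eqref{S} is well-posed.
\end{theorem}

\begin{theorem}\label{main3}
Let $0<s<d/8$. There is an operator \eqref{L} with $A=0$, $d_0=0$, $b$ bounded and $0\le\kappa\le2$, such that
\[
\sup_\xi\|q(\cdot,\xi)-\psi(\xi)\|_{C^s(\R^d)}\le\tfrac12,
\]
whose martingale problem has two solutions starting at $0$ with different laws.
\end{theorem}

\section{The martingale problems under a smallness hypothesis}

Fix a constant coefficient $a^0$ with $\kappa^0\ge\eta$ and, in case (L), $Q^0\ge\eta I$, where $0<\eta\le1$. Let $(P_t)$ be the transition semigroup of the corresponding Ornstein--Uhlenbeck process or superprocess. \emph{Periodic} will mean $2\pi$-periodic in each variable.

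\begin{theorem}\label{cons}
Let $\alpha\in(0,1)$ and $m\ge1$, with $m=d$ in case (L). There is $\gamma>0$ such that the martingale problem is well-posed whenever
\[
{\rm(L)}\quad a(z)=a^0+g_1(z),\qquad\qquad
{\rm(S)}\quad a(\mu)=a^0+e^{-2\mu(1)}\sum_lg_l(\mu(h_l)),
\]
where the $g_l:\R^m\to Y$ are periodic, $\sum_l\|g_l\|_\alpha\le\gamma$, and $h_l\in C(E;\R^m)$, $|h_l|\le1$.
\end{theorem}

Both cases follow from one principle. Let $(\cE_K)_{K\ge1}$ be an increasing family of subsets of the closed unit ball of $C_b(S)$. Let $\cW_K$ be the space of sums $F=\sum_ic_iF_i$ with $F_i\in\cE_K$ and $\sum|c_i|<\infty$. The infimum of $\sum|c_i|$ over all representations is a complete norm $\|F\|_K$, and $\|F\|_\infty\le\|F\|_K$.

\begin{hypothesis}\label{hyP}
We are given contractions $P_t$; functions $\cD_aF$, for $F\in\bigcup_K\cE_K$, which are linear in $a\in Y$; and continuous maps $w:S\to[0,1]$ and $\ell_l:S\to\R^m$. For some $M\ge1$ and all $K\ge1$:

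(P1) If $F,F'\in\cE_K$, then $FF'\in\cE_{MK}$.

(P2) $P_t\cE_K\subset\cE_{K(t)}$, where $K(t)=M\big(1+\frac K{1+tK}\big)$.

(P3) For each $a$ with $\|a\|\le1$ there are contractions $T^a_\epsilon$, $\epsilon\ge0$, independent of $K$, with the following property. If $F\in\cE_K$, the maps $\epsilon\mapsto T^a_\epsilon F(z)$ extend holomorphically from $[0,\frac1{MK})$ to the disc $|\epsilon|<\frac1{MK}$. On this disc $\|T^a_\epsilon F\|_{MK}\le1$, and the derivative at $0$ is $\cD_aF(z)$.

(P4) $\|w\,e^{i\lan k,\ell_l\ran}\|_{M(1+|k|^2)}\le M$ for all $k\in\Z^m$ and all $l$.
\end{hypothesis}

These conditions remain true if $M$ is increased.

\begin{theorem}\label{princ}
Assume Hypothesis \ref{hyP} and let $\alpha\in(0,1)$. There is $\gamma=\gamma(M,m,\alpha)>0$ with the following property. Let $g_l:\R^m\to Y$ be periodic with $\sum_l\|g_l\|_\alpha\le\gamma$, and set
\[
BF(z)=w(z)\,\big(\cD_{g(z)}F\big)(z),\qquad g=\sum_lg_l\circ\ell_l .
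\]
If $(\sigma_t)_{t\ge0}$ are signed measures of total variation at most $2$ such that
\begin{equation}\label{duh}
\sigma_t(F)=\int_0^t\sigma_{t-s}(BP_sF)\,ds,\qquad t\ge0,\quad F\in\textstyle\bigcup_K\cE_K,
\end{equation}
then $\sigma_t(F)=0$ for all such $t$ and $F$.
\end{theorem}

The proof is in the Appendix. We now check Hypothesis \ref{hyP} in the two cases.

\subsection{Analytic estimates for Ornstein--Uhlenbeck semigroups}

The next lemma replaces both scaling and hypoellipticity. It is trivial if $A=0$.

\begin{lemma}\label{remez}
There is $C_A\ge1$, depending only on $A$, such that
\[
\tau\,\psi(e^{-rA^*}\xi)\le C_A\int_0^\tau\psi(e^{-sA^*}\xi)\,ds,\qquad0\le r\le\tau\le1,\quad\xi\in\R^d.
\]
\end{lemma}

\begin{proof}
Consider the real functions $f(s)=\lan\xi,e^{-\tau sA}y\ran+{\rm const}$ on $[0,1]$. By the Cayley--Hamilton theorem, $f$ and $f'$ solve a monic linear differential equation of order $d+1$ whose constant coefficients depend continuously on $\tau\in[0,1]$. By compactness of the set of normalized solutions,
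\[
\|f\|_\infty\le C\|f\|_{L^2},\qquad\|f''\|_\infty\le C\|f'\|_\infty .
\]
The first inequality handles the quadratic part of $\psi$. For the integral part it suffices to show that $1-\cos f(s_0)\le C\int_0^1(1-\cos f)\,ds$ for $s_0\in[0,1]$. We may assume $|f(s_0)|\le\pi$. Put $V=\|f'\|_\infty$.

If $V\le1$, then $|f|\le\pi+1$. So $1-\cos f$ is comparable to $f^2$, and the first inequality applies. If $V>1$, the second inequality gives an interval $I$ of length $c$ on which $V/2\le|f'|\le V$. Then $f(I)$ has length at least $cV/2\ge c/2$, and
\[
\int_I(1-\cos f)\,ds\ge V^{-1}\int_{f(I)}(1-\cos u)\,du\ge c'.\qedhere
\]
\end{proof}

Define
\[
\Theta_\tau(\xi)=\eta\int_0^\tau\psi(e^{-sA^*}\xi)\,ds,\qquad
\cE_K=\big\{c\,e_\xi:\ \xi\in\R^d,\ |c|\le e^{-\Theta_{1/K}(\xi)}\big\}.
\]

\begin{lemma}\label{checkL}
Hypothesis \ref{hyP} holds with $\cD_a(ce_\xi)=-q_a(\xi)ce_\xi$, $w=1$ and $\ell_1(z)=z$.
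\end{lemma}

\begin{proof}
Take $M\ge24C_A/\eta$. By Lemma \ref{remez},
\begin{equation}\label{half}
\Theta_{1/(MK)}\le\tfrac12\Theta_{1/K},\qquad\frac{12\,\psi}{MK}\le\tfrac12\Theta_{1/K}.
\end{equation}
The first inequality and $\psi(\xi+\zeta)\le2\psi(\xi)+2\psi(\zeta)$ give (P1). Next,
\[
P_te_\xi=\exp\Big(-\int_0^tq_{a^0}(e^{sA^*}\xi)\,ds\Big)e_{e^{tA^*}\xi},\qquad
\Theta_{\tau+t}(e^{tA^*}\xi)=\Theta_\tau(\xi)+\eta\int_0^t\psi(e^{sA^*}\xi)\,ds .
\]
Since $\re q_{a^0}\ge\eta\psi$ and $1/K(t)\le1/K+t$, we obtain (P2).

Let $\|a\|\le1$. Then $q^-=2\psi$ and $q^+=2\psi+q_a$ are exponents of L\'evy processes, because the L\'evy measure of $2\psi$ is $\nu(dy)+\nu(-dy)\ge\nu(dy)$. Moreover $|q^\pm|\le3(1+\psi)$. Let $R^\pm_\epsilon$ be their semigroups, and set $T^a_\epsilon=\frac14(R^+_{4\epsilon}-R^-_{4\epsilon})$. This operator multiplies $e_\xi$ by $\frac14(e^{-4\epsilon q^+(\xi)}-e^{-4\epsilon q^-(\xi)})$, an entire function of $\epsilon$ with derivative $-q_a(\xi)$ at $0$. For $|\epsilon|<1/(MK)$ its modulus is at most
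\[
\tfrac12e^{12(1+\psi(\xi))/(MK)}\le e^{\Theta_{1/K}(\xi)/2}.
\]
By \eqref{half}, $T^a_\epsilon\cE_K\subset\cE_{MK}$, which proves (P3). Finally, $\psi(\xi)\le C(1+|\xi|^2)$ gives (P4) for large $M$.
\end{proof}

\subsection{Analytic estimates for superprocesses}

Let $O=\{\phi\in C(E;\mathbb C):\min\re\phi>0\}$. Let $X$ solve the martingale problem for \eqref{S}, with $a(\cdot)$ bounded. If $s\mapsto\phi_s\in O\cap D(G)$ is $C^1$ and $G\phi_s$ is continuous, then
\begin{equation}\label{chain}
\Ex e_{\phi_0}(X_t)=\Ex e_{\phi_t}(X_0)+\int_0^t\Ex\Big[X_{t-s}\big(\dot\phi_s-G\phi_s+\Psi_{a(X_{t-s})}(\phi_s)\big)\,e_{\phi_s}(X_{t-s})\Big]ds .
\end{equation}
For real $\phi$ independent of $s$ this is the martingale property. It extends to $\re\phi+\zeta\im\phi$ by analytic continuation in a vertical strip containing $\zeta=i$. The general case follows by the chain rule.

Put $N(r)=\int H(r,u)\Lambda(du)$ and $N_0(r)=r^2\Lambda([0,1/r])$. The function $N$ is convex and increasing. For $\re\lambda\ge0$ and $r=|\lambda|>0$ we have
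\begin{equation}\label{N}
\int|H(\lambda,u)|\Lambda(du)\le CN_0(r)\le3CN(r),\qquad1+c\le\frac{rN'(r)}{N(r)}\le2 .
\end{equation}
Indeed $|H(\lambda,u)|\le\min(r^2,2r/u)$, so Hypothesis \ref{hy2}(i) gives the first inequality. The second holds since $H(r,u)\ge r^2/3$ for $ru\le1$. The third follows from $r\partial_rH-H=u^{-2}\int_0^{ru}se^{-s}ds$, whose integral is at least $cN_0(r)$. The last holds because $N'$ is concave and $N'(0)=0$. In particular $N(vr)\le v^2N(r)$ for $v\ge1$, and $N(r)/r\to\infty$.

The sets $\Delta_K$ below are therefore convex and bounded:
\[
U(\lambda)=\frac{N(|\lambda|)}{\re\lambda},\qquad
\Delta_K=\{\re\lambda>0,\ U(\lambda)\le K\},\qquad
\cE_K=\{e_\phi:\phi\in C(E;\Delta_K)\}.
\]

\begin{lemma}\label{flow}
Let $M$ be large enough. For $\phi\in C(E;\Delta_K)$ the equation $\dot\phi_t=G\phi_t-\Psi_{a^0}(\phi_t)$, $\phi_0=\phi$, has a global mild solution. It takes values in $\Delta_{K(t)}$ at time $t$, and $P_te_\phi=e_{\phi_t}$.
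\end{lemma}

\begin{proof}
\emph{I Step. The equation without motion.} Fix $x$ and write $\Psi_{a^0}(x,\lambda)=b^0\lambda+J(\lambda)$, with $\lambda=p+iv$ and $r=|\lambda|$. Since $H(\lambda,u)/\lambda=u^{-2}\int_0^u(1-e^{-\lambda s})ds$, we have $\re(J(\lambda)/\lambda)\ge J(p)/p$. Also
\[
\re J(\lambda)=J(p)-I,\qquad I=\int e^{-pu}\,\frac{1-\cos vu}{u^2}\,\kappa^0(x,u)\Lambda(du)\ge0 .
\]
Restricting the integrals to $u\le1/r$ gives $J(p)+I\ge c\eta N_0(r)$. Along $\dot\lambda=-\Psi_{a^0}(x,\lambda)$, with $\varrho=rN'(r)/N(r)$, we get from \eqref{N}
\[
\frac{\dot U}U=\varrho\,\frac{\dot r}r-\frac{\dot p}p
\le|b^0|-\frac{(\varrho-1)J(p)+I}p\le\|b^0\|_\infty-c_1U .
\]
For large $M$ it follows that $\dot U<-U^2/M$ whenever $U\ge M$. On the other hand $K(t)\ge M$, $K(0)>K$ and $\dot K(t)\ge-K(t)^2/M$.

\emph{II Step. Maximum principle.} Let $\phi\in D(G)$. Since $\Psi_{a^0}$ is holomorphic on $O$, there is a maximal classical solution in $O$ \cite[Section 6.1]{Pa}. Suppose that $t$ is the first time at which $U(\phi_t(x))=K(t)$ for some $x$, and put $\lambda_0=\phi_t(x)$. The convex function $N(|\lambda|)-K(t)\re\lambda$ is nonpositive on $\phi_t(E)$ and vanishes at $\lambda_0$. Its differential there is $(\re\lambda_0)\,dU(\lambda_0)$. Hence the real function $dU(\lambda_0)[\phi_t(\cdot)]$ has a maximum at $x$, and $dU(\lambda_0)[G\phi_t(x)]\le0$. By the first step $\partial_tU(\phi_t(x))<\dot K(t)$, a contradiction.

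So $\phi_t$ has values in $\Delta_{K(t)}\subset\Delta_{K(0)}$. On this set $|J(\lambda)|\le CK(0)\re\lambda$, whence $\min\re\phi_t\ge e^{-CK(0)t}\min\re\phi$. On bounded time intervals the values of $\phi_t$ thus stay in a compact subset of the open half-plane, and the solution is global. Formula \eqref{chain} with $a\equiv a^0$ gives $P_te_\phi=e_{\phi_t}$.

A general $\phi$ is the uniform limit of $n(n-G)^{-1}\phi\in D(G)$, whose values lie in the convex hull of $\phi(E)$. By Gronwall's lemma the corresponding solutions converge uniformly on bounded time intervals, and the assertions pass to the limit.
\end{proof}

\begin{lemma}\label{checkS}
Hypothesis \ref{hyP} holds with $w(\mu)=e^{-\mu(1)}$, $\ell_l(\mu)=\mu(h_l)$ and
$\cD_ae_\phi(\mu)=w(\mu)\,\mu(\Psi_a(\phi))\,e_\phi(\mu)$.
The constant $M$ does not depend on the $h_l$.
\end{lemma}

\begin{proof}
The bound $N(2r)\le4N(r)$ gives $\Delta_K+\Delta_K\subset\Delta_{4K}$, hence (P1). Lemma \ref{flow} gives (P2). Since $U(1-i\lan k,h_l\ran)\le N(1)(1+|k|^2)$, (P4) holds.

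Let $a=(b,\kappa)$ with $\|a\|\le1$. Let $R^\pm_\epsilon$ be the semigroups of the superprocesses with $G=0$ and mechanisms $J^\pm=\Psi_{(0,\kappa^\pm)}$. Set $R^0_\epsilon F(\mu)=F(e^{-\epsilon b}\mu)$ and
\[
T^a_\epsilon=\tfrac13\,w\cdot(R^0_{3\epsilon}+R^+_{3\epsilon}-R^-_{3\epsilon}).
\]
Let $\phi\in C(E;\Delta_K)$, $\lambda=\phi(x)$ and $p=\re\lambda$. On the disc $|v-\lambda|\le p/2$ we have $|J^\pm(x,v)|\le CN(2|\lambda|)\le C'Kp$. So the equation $\partial_\epsilon v=-J^\pm(x,v)$, $v_0=\lambda$, has a holomorphic solution with values in this disc for $|\epsilon|<c/K$. It is continuous in $x$. For real $\epsilon\ge0$ in this range, \eqref{chain} gives $R^\pm_\epsilon e_\phi=e_{v_\epsilon}$.

Similarly $R^0_\epsilon e_\phi=e_{v_\epsilon}$ with $v_\epsilon=e^{-\epsilon b}\phi$, and $|\lambda|\le C(1+N(|\lambda|))\le C(1+Kp)$. After reducing $c$, in all three cases $|v_\epsilon(x)-\lambda|\le(1+p)/2$. Hence
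\[
\re(1+v_\epsilon(x))\ge\frac{1+p}2,\qquad N(|1+v_\epsilon(x)|)\le9N(|\lambda|\vee1)\le CK(1+p).
\]
Thus $w\,e_{v_\epsilon}=e_{1+v_\epsilon}\in\cE_{2CK}$. The derivative of $T^a_\epsilon e_\phi$ at $0$ is $\cD_ae_\phi$, and (P3) follows.
\end{proof}

\subsection{Proof of Theorem \ref{cons}}

Take $\gamma\le\eta/2$ as in Theorem \ref{princ}. Solutions exist by Remark \ref{exist}. We claim that each solution $Z$ satisfies
\begin{equation}\label{duh2}
\Ex F(Z_t)=\Ex P_tF(Z_0)+\int_0^t\Ex\,BP_sF(Z_{t-s})\,ds,\qquad F\in\textstyle\bigcup_K\cE_K .
\end{equation}
In case (S) this is \eqref{chain} for the curve of Lemma \ref{flow}, first for $\phi\in D(G)$ and then by the approximation used there.

In case (L) put $f(s,z)=P_{t-s}e_\xi(z)$, so that $(\partial_s+\cL)f=BP_{t-s}e_\xi$. Apply the martingale property to $\chi(z/n)f(s,z)$, where $\chi$ is a cut-off function. The functions $(\partial_s+\lan Az,D\ran)f$ and $\lan Az,D[\chi(\cdot/n)]\ran$ are bounded uniformly in $n$, and the rest of $\cL$ has bounded coefficients. So \eqref{duh2} follows by dominated convergence.

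For two solutions with the same initial law, the difference $\sigma_t$ of the marginals satisfies \eqref{duh}. By Theorem \ref{princ} its Fourier or Laplace transform vanishes. We conclude by Theorem \ref{EK}(b). \qed

\section{Proofs of Theorems \ref{main1}, \ref{main2} and \ref{main3}}

For $0<\delta\le1$ define $\pi_\delta:\R^m\to[-\delta,\delta]^m$ by applying $v\mapsto(-\delta)\vee\arcsin(\sin v)\wedge\delta$ to each coordinate. This map is periodic, $1$-Lipschitz, and equal to the identity on $[-\delta,\delta]^m$. If $f(v^0)=0$ and $f$ is $\alpha$-H\"older on $v^0+[-1,1]^m$ with constant $[f]$, then
\begin{equation}\label{retr}
\big\|f\big(v^0+\pi_\delta(\cdot-v^0)\big)\big\|_{\alpha/2}\le C_m[f]\,\delta^{\alpha/2}.
\end{equation}

\noindent\textbf{Proof of Theorem \ref{main1}.}
Existence was noted in Remark \ref{exist}. Fix $z^0$, and set $a^0=a(z^0)$ and
\[
g_1(z)=a\big(z^0+\pi_\delta(z-z^0)\big)-a^0 .
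\]
By Hypothesis \ref{hy1} and \eqref{retr}, $g_1$ is a periodic $Y$-valued map with $\|g_1\|_{\alpha/2}\le C\delta^{\alpha/2}$. For small $\delta$, Theorem \ref{cons} applies to the operator with coefficients $a^0+g_1$ and the unchanged drift $Az$. This operator agrees with $\cL$ on $\{|z-z^0|<\delta\}$. We conclude by Theorem \ref{EK}(c). \qed

\medskip\noindent\textbf{Proof of Theorem \ref{main2}.}
Hypothesis \ref{hy2}(iii) makes $a(\cdot)$ continuous, so solutions exist. Fix $\mu^0$, put $a^0=a(\mu^0)$ and $R=\mu^0(1)+1$, and take the corresponding $g_l,h_l$. Set $\hat h_l=(1,h_l)/(2R)$, $v^l=\mu^0(\hat h_l)$ and
\[
f_l(v_0,v')=e^{4Rv_0}\big(g_l(2Rv')-g_l(\mu^0(h_l))\big),\qquad(v_0,v')\in\R\times\R^m .
\]
Then $f_l(v^l)=0$, and $a(\mu)=a^0+e^{-2\mu(1)}\sum_lf_l(\mu(\hat h_l))$ for $\mu(1)\le R$. For such $\mu$ we have $\mu(\hat h_l)\in v^l+[-1,1]^{m+1}$, and the H\"older constants of the $f_l$ on these cubes are summable.

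Put $\hat g_l=f_l(v^l+\pi_{\delta_l}(\cdot-v^l))$, with $\delta_l=\delta$ for $l\le l_0$ and $\delta_l=1$ otherwise. By \eqref{retr}, taking first $l_0$ large and then $\delta$ small makes $\sum_l\|\hat g_l\|_{\alpha/2}$ as small as Theorem \ref{cons} requires. The resulting operator agrees with $\cL$ on the open set
\[
\{\mu:\ \mu(1)<R,\ |\mu(\hat h_l)-v^l|<\delta\text{ for }l\le l_0\}.
\]
We conclude by Theorem \ref{EK}(c). \qed

\begin{remark}\label{kernel}
Let $E$ be the $d$-dimensional torus and let $\rho$ be smooth. Let $c(x,u,v)$ be bounded, Borel, continuous in $x$ and uniformly $\alpha$-H\"older in $v$. We show that $\mu\mapsto c(x,u,\rho*\mu(x))$ satisfies Hypothesis \ref{hy2}(iii).

Fix $n>2d/\alpha$, and let $(\omega_{ji})_i$ be the partition of unity by hat functions on the grid of mesh $2^{-j}$. Multiply $\omega_{ji}(x)$ by the Taylor polynomial of degree $n-1$ of $\rho(\cdot-y)$ at the $i$-th node, and sum over $i$. This gives a kernel $\rho_j(x,y)$ within $C2^{-jn}$ of $\rho(x-y)$. With $c_j=c(x,u,\mu(\rho_j(x,\cdot)))$, our coefficient is
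\[
c_0+\sum_{j\ge0}\sum_i\omega_{ji}\,(c_{j+1}-c_j).
\]
Each term is a uniformly $\alpha$-H\"older function of a bounded number of integrals of $\mu$ against translates of derivatives of $\rho$. For $\mu(1)\le R$ the terms of index $j$ are bounded by $C_R2^{-jn\alpha}$, so we may truncate them at this level. Their norms $\|\cdot\|_{\alpha/2}$ are then $O(2^{-jn\alpha/2})$. There are $O(2^{jd})$ such terms, so the norms are summable.
\end{remark}

\noindent\textbf{Proof of Theorem \ref{main3}.}
We attach a sign to each scale and let each scale copy the sign of the next finer one. A sign can then come in from infinity, as in the examples of non-uniqueness for spin systems \cite[Chapter I]{Lig}.

\emph{I Step. The operator.} Choose $\epsilon\in(0,1)$ with $8s<(1-\epsilon)d$. For $k\ge k_0$, with $k_0$ large, put
\[
N_k=2^{2^k},\qquad\delta_k=N_k^{-2},\qquad n_k=\lfloor N_k^{1-\epsilon}\rfloor,\qquad I_k=\{\pm1,\dots,\pm n_k\}^d .
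\]
Note that $\delta_{k-1}=N_k\delta_k$. The Rudin--Shapiro signs $(\rho_n)_{n\ge0}$ satisfy $\rho_0=1$, $\rho_3=-1$ and $|\sum_{n\in I}\rho_ne^{int}|\le C|I|^{1/2}$ for all intervals $I$ and all real $t$ (see \cite{Ru}, and split $I$ into dyadic blocks). For $m\in\Z^d$ put $c_k(m)=\prod_i\rho_{m_i\bmod N_k}$.

Take a smooth $\chi$ with values in $[0,1]$, supported in $(-\frac12,\frac12)^d$ and equal to $1$ on $[-\frac14,\frac14]^d$. Set $S_k(z)=\sum_mc_k(m)\chi(z/\delta_k-m)$ and
\[
\cL f(z)=\sum_{k\ge k_0}\frac{2^k}{|I_k|}\sum_{j\in I_k}\big(1+S_{k+1}(z)S_k(z+\delta_kj)\big)\big(f(z+\delta_kj)-f(z)\big).
\]
Since $\sum_k2^kn_k\delta_k<\infty$, this operator has the form \eqref{L}, where $\nu$ gives mass $2^k/|I_k|$ to each point of $\delta_kI_k$. The $k$-th term of $q(z,\xi)-\psi(\xi)$ is
\[
2^kS_{k+1}(z)\sum_m\chi(z/\delta_k-m)\,\frac1{|I_k|}\sum_{j\in I_k}c_k(m+j)\big(1-e^{i\delta_k\lan j,\xi\ran}\big).
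\]
Its $C^s$-norm is at most $C2^k\delta_{k+1}^{-s}n_k^{-d/2}\le C'2^kN_k^{4s-(1-\epsilon)d/2}$. For large $k_0$ this proves the bound on the symbol. The same estimate shows that the total rate of the jumps of level $k$ lies in $[2^{k-1},2^{k+1}]$.

\emph{II Step. Two solutions.} Let $\cL_n$ contain only the levels $k<n$. Let $Z^{n,+}$ and $Z^{n,-}$ be the Markov chains generated by $\cL_n$, starting at $0$ and at $(3\delta_n,0,\dots,0)$. Their conditional expected variation over a time $h$ is at most $Ch$, so they are tight by Aldous' criterion. Since $\cL_nf\to\cL f$ uniformly and $\cL f\in C_b(\R^d)$, all limit points solve the martingale problem for $\cL$ and start at $0$.

Consider the event that, for every $k\ge k_0$, the jumps of levels greater than $k$ in $[0,1]$ have total length at most $\delta_k/8$. By Markov's inequality its complement has probability at most $C\sum_{k\ge k_0}\sum_{i>k}2^iN_i^{-\epsilon}$, which is below $1/10$ for large $k_0$.

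On this event, for $t\le1$ and $k_0\le k\le n$, the point $Z^{n,\pm}_t$ is within $\delta_k/4$ of a point of $\delta_k\Z^d$ which moves only at jumps of level at most $k$. Since $c_k$ is $N_k$-periodic, $S_k(Z^{n,\pm}_t)\in\{-1,1\}$ can change only at jumps of level $k$. By the form of the rates, after such a jump it equals $S_{k+1}(Z^{n,\pm}_t)$.

For $Z^{n,+}$ all these signs start at $1$, and so remain $1$. For $Z^{n,-}$ the sign $S_n$ is constantly $-1$. Hence $S_{k_0}=-1$ once jumps of levels $n-1,n-2,\dots,k_0$ have occurred in this order. The mean time needed is at most $\sum_{k\ge k_0}2^{1-k}$, so for large $k_0$ it exceeds $1/2$ with probability below $1/10$. Therefore
\[
\pm\,\Ex\int_{1/2}^1S_{k_0}(Z^{n,\pm}_t)\,dt\ge\frac3{10}.
\]
These inequalities pass to the limit, and the two limit laws are different. \qed

\appendix
\section{Appendix: a perturbation principle}

We prove Theorem \ref{princ}. The operators $P_t$ and $T^a_\epsilon$ act term by term on $\cW_K$. For complex $\epsilon$ the result does not depend on the representation of $F$, by analytic continuation from $\epsilon\ge0$. The map $\epsilon\mapsto T^a_\epsilon F\in\cW_{MK}$ is holomorphic. Indeed, a locally bounded map into a Banach space is holomorphic if its compositions with a separating family of continuous functionals are \cite[Theorem 3.1]{AN}, and here we use point evaluations. Its derivative at $0$ extends $\cD_a$ to $\cW_K$, and Cauchy's estimate gives
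\begin{equation}\label{cauchy}
\|\cD_aF\|_{MK}\le MK\|a\|\,\|F\|_K .
\end{equation}

\subsection{Decomposition of H\"older coefficients}

A \emph{block of size} $L\ge1$ is a finite sum $\sum_i\chi_i\cD_{a_i}$ with
\[
\|a_i\|\le1,\qquad\sum_i|\chi_i(z)|\le1\ \ (z\in S),\qquad\sum_i\|\chi_i\|_L\le L .
\]

\begin{lemma}\label{blocks}
Let $\theta=\alpha/(8m+8)$. There are blocks $B_j$ of sizes $L_j$ and numbers $\varepsilon_j\ge0$ such that $BF=\sum_j\varepsilon_jB_jF$, with uniform convergence for each $F\in\cW_K$, and
\[
\sum_j\varepsilon_jL_j^{2\theta}\le C(M,m,\alpha)\sum_l\|g_l\|_\alpha .
\]
\end{lemma}

\begin{proof}
It suffices to treat one pair $(g,\ell)=(g_l,\ell_l)$ with $\|g\|_\alpha=1$. Let $\Phi_n(v)=\sum_{|k|<n}(1-|k|/n)e^{ikv}$ be the Fej\'er kernel. For $x$ in the grid of mesh $2\pi2^{-j}$ on $(\R/2\pi\Z)^m$ set
\[
p_{j,x}(v)=\prod_{i=1}^m2^{-j}\Phi_{2^j}(v_i-x_i).
\]
These trigonometric polynomials are nonnegative and add up to $1$. The Fourier coefficients of each have $\ell^1$-norm $1$. Since $\Phi_n(v)\le\min(n,\pi^2/(nv^2))$ for $|v|\le\pi$, and $\alpha<1$, we have $\sum_xp_{j,x}(v)\,{\rm dist}(v,x)^\alpha\le C2^{-j\alpha}$. So $\sum_xp_{j,x}g(x)\to g$ uniformly, and by telescoping
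\[
g=g(0)+\sum_{j\ge0}\sum_{x,x'}p_{j,x}\,p_{j+1,x'}\,\big(g(x')-g(x)\big).
\]
Moreover $\sum_{x,x'}p_{j,x}p_{j+1,x'}\|g(x')-g(x)\|\le\varepsilon_j:=C2^{-j\alpha}$.

The $j$-th block is formed by the unit vectors in the directions $g(x')-g(x)$, with the weights
\[
\chi_{x,x'}=\varepsilon_j^{-1}\|g(x')-g(x)\|\;w\cdot(p_{j,x}p_{j+1,x'})\circ\ell .
\]
There are at most $2^{(2j+1)m}$ weights, and the polynomials have degree less than $3\cdot2^j$ in each variable. By (P4) we can take $L_j=C2^{(2m+2)j}$, so that $\varepsilon_jL_j^{2\theta}\le C2^{-j\alpha/2}$. The term $g(0)$ gives a block of size $M$. Convergence follows from \eqref{cauchy}.
\end{proof}

\subsection{The global estimate}

The exponent in the next lemma does not depend on the number of variables. This is why we estimate all factors of the perturbation series at once.

\begin{lemma}\label{two}
Let $f$ be holomorphic on the unit polydisc of $\mathbb C^n$. Suppose that $|f|\le L$ there, with $L\ge1$, and that $|f|\le1$ on $(-1,1)^n$. Then, for $0<\theta\le1$, the Taylor coefficient of $\zeta_1^2\cdots\zeta_n^2$ has modulus at most $(9\theta^{-2})^nL^\theta$.
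\end{lemma}

\begin{proof}
Let $r=\theta/3$ and $\zeta=x+iy$, with all $|\zeta_k|\le r$. The function $u\mapsto f(x+uy/(2r))$ is holomorphic near the closed unit disc. It is bounded by $L$ there, and by $1$ on $[-1,1]$. In the upper half-disc the harmonic measure of the semicircle is $\frac2\pi\arg\frac{1+u}{1-u}$. At $u=2ri$ this equals $\frac4\pi\arctan2r\le\theta$. Since the logarithm of the modulus is subharmonic, $|f(\zeta)|\le L^\theta$. Now apply Cauchy's estimate on the polydisc of radius $r$.
\end{proof}

\begin{lemma}\label{global}
Let $\|F\|_{K'_0}\le1$ and $t_1,\dots,t_n\ge0$, and let $B_1,\dots,B_n$ be any blocks, of sizes $L_1,\dots,L_n$. Define
\[
K_k=M\Big(1+\frac{K'_{k-1}}{1+t_kK'_{k-1}}\Big),\qquad K'_k=M^2K_kL_k .
\]
Then $B_nP_{t_n}\cdots B_1P_{t_1}F\in\cW_{K'_n}$ and, for $0<\theta\le1$,
\[
\|B_nP_{t_n}\cdots B_1P_{t_1}F\|_\infty\le\prod_{k=1}^n9\theta^{-2}MK_kL_k^\theta .
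\]
\end{lemma}

\begin{proof}
For $B_k=\sum_i\chi_i\cD_{a_i}$ set $T^{(k)}_\epsilon=\sum_i\chi_iT^{a_i}_\epsilon$. For $\epsilon\ge0$ this is a contraction. For complex $|\epsilon|<1/(MK_k)$, by (P1) and (P3), it maps $\cW_{K_k}$ into $\cW_{K'_k}$ with norm at most $L_k$. Its derivative at $0$ is $B_k$. By (P2), $P_{t_k}$ maps $\cW_{K'_{k-1}}$ into $\cW_{K_k}$ with norm at most $1$. Fix $z\in S$ and put
\[
f(\zeta)=\Big(T^{(n)}_{\zeta_n^2/(MK_n)}P_{t_n}\cdots T^{(1)}_{\zeta_1^2/(MK_1)}P_{t_1}F\Big)(z).
\]
On the unit polydisc $f$ is bounded by $\prod_kL_k$ and separately holomorphic, hence holomorphic. For real $\zeta$ all the factors are contractions, so $|f(\zeta)|\le1$. The coefficient of $\zeta_1^2\cdots\zeta_n^2$ is $\prod_k(MK_k)^{-1}$ times $B_nP_{t_n}\cdots B_1P_{t_1}F(z)$. Apply Lemma \ref{two}.
\end{proof}

\subsection{Proof of Theorem \ref{princ}}

By \eqref{cauchy} and dominated convergence, \eqref{duh} holds on every $\cW_K$. Take $\theta,\varepsilon_j,B_j,L_j$ from Lemma \ref{blocks}, and let $F\in\cE_{K'_0}$. We iterate the inequality
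\[
|\sigma_t(F)|\le\sum_j\varepsilon_j\int_0^t|\sigma_{t-s}(B_jP_sF)|\,ds
\]
$n$ times, using upper integrals so that no further measurability is needed. Since $t_1+\dots+t_n\le t$, Lemma \ref{global} gives
\begin{equation}\label{iter}
|\sigma_t(F)|\le2e^t\sum_{j_1,\dots,j_n}\int_{[0,\infty)^n}\prod_{k=1}^n\Big(9\theta^{-2}M\,\varepsilon_{j_k}L_{j_k}^\theta\,K_k\,e^{-t_k}\Big)dt_1\cdots dt_n .
\end{equation}
Here $K_k$ and $K'_k$ are built from the sizes $L_{j_k}$. We have $(K'_k)^\theta\le M^2K_k^\theta L_{j_k}^\theta$ and
\[
\int_0^\infty e^{-t_k}K_k^{1+\theta}dt_k\le2M^2\Big(1+\frac{(K'_{k-1})^\theta}\theta\Big)\le\frac{4M^2}\theta(K'_{k-1})^\theta .
\]
Multiply the $k$-th factor in \eqref{iter} by $(K'_k)^\theta$, integrate in $t_k$ and sum over $j_k$. By these two bounds the result is at most $\Gamma\,(K'_{k-1})^\theta$, where
\[
\Gamma=36M^5\theta^{-3}\sum_j\varepsilon_jL_j^{2\theta}.
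\]
Insert $(K'_n)^\theta\ge1$ in \eqref{iter} and use this for $k=n,n-1,\dots,1$. We obtain
\[
|\sigma_t(F)|\le2e^t(K'_0)^\theta\,\Gamma^n .
\]
By Lemma \ref{blocks}, $\Gamma<1$ if $\gamma=\gamma(M,m,\alpha)$ is small enough. Letting $n\to\infty$ gives $\sigma_t(F)=0$. \qed

\end{document}
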